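\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathfrak e}
\newcommand{\ls}{\lesssim}
\newcommand{\rd}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ric}{\mathrm{Ric}}

\title[Smooth naked singularities for Einstein-Maxwell-Vlasov]{Naked singularities from $C^\infty$ weak-field data for the Vlasov-Maxwell system coupled to gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Einstein-Maxwell-Vlasov system with any charge-to-mass ratio. We construct $C^\infty$ spherically symmetric, asymptotically flat data, with compactly supported particle density and arbitrarily small $2m/r$, for which the momentum support blows up in finite time and a naked singularity forms. In particular, global existence in Schwarzschild time fails for the Einstein-Vlasov system in the $C^\infty$ class. The solutions continue smoothly across the whole Cauchy horizon. The continued solution can be arranged to have a single singular point, or to be singular at the center exactly on a prescribed compact set of times.
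\end{abstract}

\maketitle

\section{Introduction}

We study a collisionless gas of particles of mass $1$ and charge $\e\in\R$, moving in the electromagnetic and gravitational fields which it creates. The unknowns are a Lorentzian metric $g$ in dimension $3+1$, a closed two-form $F$, and a particle density $f\ge0$ on the future unit mass shell. The Einstein-Maxwell-Vlasov system reads
\begin{align}
&f\mbox{ is constant along the solutions of }\ \nabla_pp^\alpha=\e F^\alpha{}_\beta p^\beta,\label{vlasov}\\
&\nabla_\beta F^{\alpha\beta}=4\pi\e\int p^\alpha f\,\frac{dp}{p^0},\label{maxwell}\\
&\Ric_{\alpha\beta}-\tfrac12(\mathrm{tr}\,\Ric) g_{\alpha\beta}=8\pi\int p_\alpha p_\beta f\,\frac{dp}{p^0}+2F_{\alpha\gamma}F_\beta{}^\gamma-\tfrac12g_{\alpha\beta}F_{\gamma\delta}F^{\gamma\delta}.\label{einstein}
\end{align}
Here $p\in\R^3$ is the momentum in an orthonormal frame and $p^0=\sqrt{1+|p|^2}$. Equations \eqref{vlasov}-\eqref{maxwell} on Minkowski space form the relativistic Vlasov-Maxwell system. The case $\e=0$, $F=0$ is the Einstein-Vlasov system. In these units, large $|\e|$ means that gravity is weak compared with electric repulsion.

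Our solutions are spherically symmetric, with radial electric field $Q/r^2$ and metric
\begin{equation}\label{metric}
g=-e^{2\nu}dt^2+\frac{dr^2}{1-\mu}+r^2d\omega^2,\qquad \mu=\frac{2m}r .
\end{equation}
The coordinate $t$ can be reparametrized. It is called Schwarzschild time if $\nu\to0$ as $r\to\infty$.

\subsection{Notation}
We write $\rho$ for the total energy density, $|\Ric|^2=\Ric_{\alpha\beta}\Ric^{\alpha\beta}$, and
$$\mathcal P(t)=\sup\{|p|:\ f(t,\cdot,p)\not\equiv0\}.$$
Instead of $r,\nu,Q$ we mostly use
$$x=\log r,\qquad \xi=x-\nu,\qquad z=Q/r,\qquad h=\sqrt{1-\mu},\qquad U=(\mu,\xi,z).$$
Subscripts $t$ and $x$ denote derivatives, and $y_+=\max(y,0)$. We write $a\ls b$ for $a\le Cb$, and $a\approx b$ for $a\ls b\ls a$. The dependence of the constants is specified in Section \ref{sec.static}.

\subsection{Main results}
On Minkowski space, Glassey-Strauss \cite{GS} proved that a classical solution continues as long as $\mathcal P$ is bounded. Luk-Strain \cite{LS} extended this criterion to non-compact momentum support and derived criteria in terms of moments; see also \cite{Pallard,Kunze,Patel}. Wang \cite{Wang} treated large cylindrically symmetric data. The recent preprint \cite{OAI} proves that $\mathcal P$ stays finite for all smooth data with compactly supported density. Thus in flat space the criterion is always satisfied.

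The same criterion governs the self-gravitating problem.

\begin{theorem}[Rein-Rendall \cite{RR}, Rein-Rendall-Schaeffer \cite{RRS}]
Let $\e=0$, and let $0\le f_0\in C^1_c$ be spherically symmetric with $2m/r<1$. There is a unique solution on a maximal interval $[0,T)$ of Schwarzschild time. If $T<\infty$, then $\mathcal P$ is unbounded and the first singularity is at the center.
\end{theorem}

Black holes form only in infinite Schwarzschild time, and it has been conjectured that always $T=\infty$; see \cite{An,DR} for the conjecture and its relation to cosmic censorship. Our first theorem shows that the conjecture fails for $C^\infty$ data, for every charge, even if the gravitational field is initially as weak as we please.

\begin{theorem}\label{main.1}
Let $\e\in\R$ and $\delta>0$. There is a $C^\infty$ spherically symmetric initial data set on $\R^3$ for \eqref{vlasov}-\eqref{einstein}, with $f_0$ compactly supported in position and momentum, which is Reissner-Nordstr\"om outside a ball, satisfies
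\begin{equation}\label{weak.data}
\sup_{r>0}\Big(\frac{2m}{r}+8\pi r^2\rho\Big)<\delta,
\end{equation}
and has the following properties.
\begin{enumerate}
\item The solution exists on a finite interval $[0,T)$ of Schwarzschild time and satisfies $2m/r<2/3$. As $t\uparrow T$, both $\mathcal P(t)$ and $\sup_r|\Ric|^2$ tend to infinity.
\item The maximal future development contains no trapped or marginally trapped sphere of symmetry, and its future null infinity is incomplete. The outgoing null cone from the singular point reaches infinity and is a Cauchy horizon.
\item The development extends across the whole of this cone as a $C^\infty$ solution of \eqref{vlasov}-\eqref{einstein}.
\end{enumerate}
\end{theorem}

Our second theorem describes what can happen after the first singularity.

\begin{theorem}\label{main.2}
Let $\e\in\R$, $\delta>0$, and let $K\subset(0,1)$ be any non-empty compact set. There is a $C^\infty$ solution of the form \eqref{metric} on
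$$\big([0,1]\times\R^3\big)\setminus\big(K\times\{0\}\big)$$
whose data at $t=0$ are as in Theorem \ref{main.1}. Every slice is Reissner-Nordstr\"om outside a ball. We have $2m/r<2/3$ everywhere, and $2m/r<\delta$ at $t=1$. For each $t\in K$,
$$\lim_{r\to0}\frac{2m}r=\frac23,\qquad \liminf_{r\to0}r^4|\Ric|^2>0 .$$
\end{theorem}

If $K$ is a point, a weak field therefore develops one singular event and then becomes smooth and weak again.

\begin{remark}
The closest earlier constructions for collisionless matter are the self-similar solutions of Mart\'in-Garc\'ia-Gundlach \cite{MG}, where $f$ is unbounded, and those of Rendall-Vel\'azquez \cite{RV}, where $f$ is a singular measure. Both concern massless particles. Naked singularities arise from smooth data for dust \cite{C84} and perfect fluids \cite{GHJ}. The examples \cite{C94,RSR,Zheng} for scalar fields and vacuum have limited regularity.
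\end{remark}

\begin{remark}
Andr\'easson \cite{An} excluded blow-up when $3m\le r$ and the matter is ingoing. Theorem \ref{main.1} shows that $3m<r$ alone does not suffice.
\end{remark}

\begin{remark}
We make no claim about generic data, so weak cosmic censorship in the sense of \cite{C99} is not contradicted. In fact the data are obtained as $C^\infty$ limits of data whose solutions are smooth on all of $[0,1]\times\R^3$.
\end{remark}

\subsection{Strategy of proof}

\subsubsection{Static solutions}
For ultra-relativistic particles, mass and charge are lower order effects. Without them there is, for each $n>1$, a static scale invariant solution with
$$e^{\xi}\approx r^{1/n},\qquad \mu=\mu_n=\frac{(n-1)(2n-1)}{3n^2-3n+1},\qquad f\approx L^{2n-4},$$
where $L$ is the angular momentum. Solutions of this kind go back to \cite{BZ}. Particles of bounded energy acquire unbounded momentum as they fall towards $r=0$. We regularize the center by removing the particles of impact parameter less than $e^{\iota}$. We then let $\iota=\iota(t)$ tend to $-\infty$ in finite time.

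\subsubsection{Integrating outwards}
We do not try to follow this family by forward evolution. In our backgrounds every particle has exactly one pericenter, that is, one point of closest approach, and we prescribe $f$ there. The matter at radius $r$ then depends only on the fields at radii $\le r$, and the system becomes a Volterra equation in $r$. The Cauchy data are read off at the end. Prescribing data where a beam turns around is also central in Kehle-Unger \cite{KU}, who then solve in time.

Changes in time are slow compared with the light crossing time $e^\xi$, which yields an approximate solution to infinite order at $r=0$. The Volterra structure removes the error. This division into two steps is familiar from Fuchsian methods \cite{KR} and from blow-up constructions such as \cite{KST}.

\subsubsection{Smoothness}
The particles which drive the collapse leave a trace in the data of size $L^{2n-4}$ at scale $L$. A fixed $n$ would therefore give only finitely many derivatives, and this is the main difficulty. We let $n$ vary with the scale. It is close to $1$ at the scales present initially, which gives \eqref{weak.data}, and it tends to infinity at the singularity.

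In that limit the solution approaches an Einstein cluster \cite{E} of circular light rays. The particles become trapped and the constants in the Volterra estimate diverge. We construct the approximate solution uniformly over all sufficiently slow growth rates of $n$. Its error then vanishes at a rate independent of that choice. Only afterwards do we choose $n$ to grow so slowly that the error beats the divergence.

\subsection{Outline of the paper}
Section \ref{sec.red} contains the reduced equations. The static backgrounds are built in Section \ref{sec.static}, and the characteristics are estimated in Section \ref{sec.char}. We construct approximate solutions in Section \ref{sec.app} and exact solutions near the center in Section \ref{sec.exact}. Theorems \ref{main.1} and \ref{main.2} are proved in Section \ref{sec.proof}.

\section{The reduced equations}\label{sec.red}

Let $w$ be the radial component of $p$, and define the moments $\cM=(D,P,N)$ by
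$$D=8\pi r^2\int p^0f\,dp,\qquad P=8\pi r^2\int\frac{w^2}{p^0}f\,dp,\qquad N=\frac{4\pi r^2}h\int f\,dp .$$
The $tt$ and $rr$ components of \eqref{einstein} and Gauss' law are
\begin{equation}\label{reduced}
U_x=G(U,\cM):=\Big(D+z^2-\mu,\ \ 1-\frac{\mu+P-z^2}{2(1-\mu)},\ \ \e N-z\Big).
\end{equation}

\begin{proposition}\label{prop.bianchi}
Let $U$, $f$ be smooth on $\R\times\{0<r\le R\}$, with locally bounded momentum support, and satisfy \eqref{vlasov} and \eqref{reduced}. Suppose that $f=\mu=z=0$ near $r=0$, locally uniformly in $t$. Then \eqref{maxwell} and \eqref{einstein} hold.
\end{proposition}

\begin{proof}
Conservation of charge and Gauss' law show that $Q_t+4\pi\e r^2e^\nu\int (w/p^0)f\,dp$ is independent of $r$. It vanishes near $r=0$, which gives \eqref{maxwell}. Hence the difference $E$ of the two sides of \eqref{einstein} is divergence free. Since $E_{tt}=E_{rr}=0$, the $t$ component of its divergence gives $\rd_r(r^2e^\nu h^{-1}E^r{}_t)=0$. Near $r=0$ the metric is flat, so $E^r{}_t=0$. The $r$ component of the divergence now shows that the angular part of $E$ vanishes.
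\end{proof}

For momenta with conserved angular momentum $L=r\sqrt{|p|^2-w^2}>0$, introduce
\begin{equation}\label{variables}
\begin{gathered}
\ell=\log L,\qquad \sinh\eta=\frac{rw}{hL},\qquad \sigma=\sqrt{1+h^2\sinh^2\eta},\\
a=\frac1{|p|}=\frac r{L\sigma},\qquad \zeta=\xi-\log\sigma,\qquad \Phi=16\pi^2L^4f .
\end{gathered}
\end{equation}
Pericenters will correspond to $\eta=0$, and $e^\zeta$ is the impact parameter. Note that $\sigma/\cosh\eta$ is a smooth positive function of $(\mu,\tanh\eta)$ for $\mu<1$. Set
$$\Theta_0=\rd_x\zeta=\xi_x+\frac{\mu_x\sinh^2\eta}{2\sigma^2},\qquad \Theta=\Theta_0-(1-\xi_x)a^2+\frac{\e za\sqrt{1+a^2}}h .$$

\begin{proposition}
Where $\Theta>0$, the characteristics can be parametrized by $\eta$, and
\begin{equation}\label{char}
\frac{dt}{d\eta}=\frac{e^\xi\sqrt{1+a^2}\cosh\eta}{\sigma\Theta},\qquad \frac{dx}{d\eta}=\frac{h^2\sinh\eta\cosh\eta}{\sigma^2\Theta},
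\end{equation}
\begin{equation}\label{zeta}
\frac{d\zeta}{d\eta}=\zeta_t\frac{dt}{d\eta}+\frac{h^2\sinh\eta\cosh\eta}{\sigma^2}\,\frac{\Theta_0-\Theta}\Theta .
\end{equation}
The moments are
\begin{equation}\label{moments}
\cM=\frac1{r^2}\iint\Big(h\sigma\sqrt{1+a^2},\ \frac{h^3\sinh^2\eta}{\sigma\sqrt{1+a^2}},\ \frac{a\sigma}2\Big)\Phi\cosh\eta\,d\eta\,d\ell .
\end{equation}
\end{proposition}

\begin{proof}
The momentum conjugate to $x$ is $y=L\sinh\eta$. The geodesic Hamiltonian is
$$H=e^{-\xi}\sqrt{r^2+h^2y^2+L^2}=e^{-\xi}L\sigma\sqrt{1+a^2}.$$
The equations of motion are $\dot x=\rd_yH$ and $\dot y=-\rd_xH+\e zre^{-\xi}/h$. The second gives $\dot\eta=e^{-\xi}\sigma\Theta/(\sqrt{1+a^2}\cosh\eta)$, and \eqref{char} follows. Equation \eqref{zeta} is the chain rule. For \eqref{moments}, use $dp=2\pi hL^3r^{-3}\cosh\eta\,d\eta\,d\ell$.
\end{proof}

It will be important that \eqref{char} contains no time derivative of $U$.

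\section{Static backgrounds}\label{sec.static}

Fix $0\le\varphi\in C_c^\infty((0,1))$ with $\int\varphi=1$. Given a profile $\Gamma(t,\zeta)\ge0$, put
$$\Psi(t,\zeta,\ell)=\varphi(\ell-\zeta)\Gamma(t,\zeta).$$
Insert $a=0$ and $\Phi=\Psi$ in \eqref{moments}. The substitution $\sinh\eta_1=h\sinh\eta$ gives the value
\begin{equation}\label{M0}
\cM_0(t,x,\xi)=r^{-2}(A,B,0),\qquad (A,B)(t,\xi)=\int(\cosh^2\eta,\sinh^2\eta)\,\Gamma(t,\xi-\log\cosh\eta)\,d\eta .
\end{equation}
We write $G_0(U)=G(U,\cM_0(t,x,\xi))$. For each fixed $t$, the ordinary differential equation $U_x=G_0(U)$ with $z=0$ describes a static massless solution.

Fix $0<\kappa\le1/100$, and set $n_0=1+\kappa$ and $\theta=\kappa/4$. The backgrounds depend on the following parameters.
\begin{itemize}
\item A small $\ep>0$, with $R=\ep^{n_0}$, and a number $\zeta_*\le2\log\ep$.
\item A bounded smooth function $\iota:\R\to(-\infty,2\log\ep]$ with $|\iota^{(j)}|\le c_j|\iota|^{j+1}$ for $j\geq1$, where $(c_j)_{j\ge1}$ is a fixed sequence.
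\item A \emph{gauge}, that is, a non-decreasing, unbounded, $1$-Lipschitz function $\Lambda:[0,\infty)\to[1,\infty)$ with $\Lambda(y)\le\log(e+y)$ and $\Lambda(y^2)\le2\Lambda(y)$.
\end{itemize}
There is a gauge below any function $\ge1$ which tends to infinity. Unless we say otherwise, \emph{all constants, including the smallness threshold for $\ep$, are independent of these parameters}. They may depend on $\kappa$, $\e$, $\varphi$, $(c_j)$ and the number of derivatives.

Given the background $\bar U=(\bar\mu,\bar\xi,0)$ below, we write $s=e^{\bar\xi}$ and $\Lambda=\Lambda(|\bar\xi|)$. We say that $u\in\cS^\gamma$ if
$$|\rd^\alpha u|\le C_{\alpha,\gamma'}\,s^{\gamma'}\qquad\mbox{for all }\alpha\mbox{ and all }\gamma'<\gamma .$$
Here $\rd$ stands for $\rd_t,\rd_x$, and also for $\rd_\eta,\rd_\ell$ if $u$ depends on these variables. Set $\cS^\infty=\bigcap_\gamma\cS^\gamma$.

\begin{proposition}\label{prop.static}
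There are a constant $c_0$, a smooth profile $\Gamma$, and a smooth solution $\bar U$ of $\bar U_x=G_0(\bar U)$ on $\R\times\{0<r\le2R\}$ with the following properties. At time $t$ they depend on $\iota$ only through $\iota(t)$.
\begin{enumerate}
\item[(i)] We have $0\le\bar\mu\le\frac23-c/\Lambda$, $\ \bar\xi_x\le1$, $\ \Lambda^{-1}\ls\bar\Theta_0\ls1$ for all $\eta$, and $|\bar\xi|\le|x|\ls\Lambda|\bar\xi|$. Also $s\approx\ep$ for $r\approx R$, and $\bar\mu,\bar\xi_x,\bar\xi_t\in\cS^0$.
\item[(ii)] $\Gamma(t,\zeta)=0$ if and only if $\zeta\le\iota(t)$. Where $\bar\xi\le\iota$ we have $\bar\mu=0$ and $\bar\xi_x=1$. For any fixed $C$, we have $r/s\ls s^{2\theta}$ where $\bar\xi\ge\iota-C$.
\item[(iii)] For all $(t,x)$, all $t'$, all $d\ge-1$ and all $\beta>0$,
$$r^{-2}\big|\rd^\alpha\Gamma(t',\bar\xi(t,x)-d)\big|\ls_{\alpha,\beta}s^{-\beta}e^{-(2+\kappa)d}.$$
For $\Gamma$ and $\rd_\zeta\Gamma$ one can replace $s^{-\beta}$ by $\Lambda^C$.
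\item[(iv)] The fundamental matrix of $W_x=\rd_UG_0(\bar U)W$ from $x'$ to $x\ge x'$ has norm $\ls\Lambda(|\bar\xi(t,x')|)^C$.
\item[(v)] Where $\max(\bar\xi,\iota)\ge\zeta_*$, we have $\bar\mu\le3\kappa$, $\ \bar\mu+\bar\mu_x\le3\kappa$ and $\bar\xi_x\ge1-3\kappa$. Everywhere $1/\bar\xi_x\ls1+(\zeta_*-\bar\xi)_+$. Where $\bar\xi\ge\iota+c_0$, we have $\bar\mu+\bar\mu_x\ge\kappa/2$.
\item[(vi)] Fix $\ep,\zeta_*,\Lambda$. Uniformly in $\iota$, we have $|\rd^\alpha\Gamma|\le C_{\alpha,j}e^{j\zeta}$ on $\zeta\le0$ for all $\alpha,j$, and $\bar\mu\to2/3$ as $\bar\xi\to-\infty$ and $\bar\xi-\iota\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit the bars and use $\xi$ as the independent variable. Integration by parts gives $B_\xi=A+B$. Where $B>0$, define $\hat n=\frac12(1+A/B)$. Then $X=(\mu,P)$, with $P=r^{-2}B$, satisfies
\begin{equation}\label{planar}
q\frac{d\mu}{d\xi}=(2\hat n-1)P-\mu,\qquad q\frac{dP}{d\xi}=2P(\hat nq-1),\qquad q:=\xi_x=\frac{2-3\mu-P}{2(1-\mu)} .
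\end{equation}
Conversely $x=\frac12\log(B/P)$. If $\Gamma=e^{2n\zeta}$, then $\hat n=n$.

\emph{Step 1. Slowly varying exponents.}
For $\hat n\equiv n\ge n_0$, the system has the equilibrium $X_n=(\mu_n,P_n)$, where $P_n=\mu_n/(2n-1)$ and $q=1/n$. The number $\mu_n$ increases to $2/3$, and $0.9\kappa\le\mu_{n_0}\le\kappa$. The Jacobian at $X_n$ is
$$J_n=n\begin{pmatrix}-1&2n-1\\2nP\rd_\mu q&2nP\rd_Pq\end{pmatrix}.$$
Since $\rd_\mu q,\rd_Pq<0$, it has negative trace and positive determinant. Let $H_n>0$ solve $H_nJ_n+J_n^TH_n=-I$, and write $|W|_n^2=\langle H_nW,W\rangle$.

Choose a small smooth function $\varrho(n)>0$, let $\cO_n=\{|X-X_n|_n\le\varrho(n)\}$, and then choose a much smaller continuous function $\delta_0(n)>0$. We can arrange the following. Suppose that a function $n(\xi)\ge n_0$ satisfies
\begin{equation}\label{slow}
|n'|\le\delta_0(n),\qquad |\hat n-n|\le\delta_0(n).
\end{equation}
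Then the condition $X\in\cO_{n(\xi)}$ is preserved as $\xi$ increases. Indeed, on the boundary the derivative of $|X-X_n|_n^2-\varrho(n)^2$ is at most $-\frac12|X-X_n|^2+C(n)\delta_0(n)<0$. Moreover, in $\cO_n$,
\begin{equation}\label{close}
|q^{-1}-n|\le\frac\kappa2,\qquad|\mu-\mu_n|\le\frac\kappa{10n},\qquad|\mu_x|\le\frac{\kappa q}{10},\qquad \frac{P_n}2\le P\le\frac{3P_n}2,
\end{equation}
and solutions of the linearized system obey
\begin{equation}\label{lyap}
\frac d{d\xi}|W|_n^2\le-\frac14|W|^2 .
\end{equation}

By dominated convergence in \eqref{M0}, there are continuous positive functions $d_1(n)$, $\delta_1(n)$ with the following property. If $\Gamma(\xi-d)\le e^{-2n_0d}\Gamma(\xi)$ for all $d\ge0$, and $|\Gamma'/(2\Gamma)-n|\le\delta_1(n)$ on $[\xi-d_1(n),\xi]$, then $|\hat n(\xi)-n|\le\delta_0(n)$.

Fix a smooth, non-decreasing, unbounded function $\mathsf n(y)$, equal to $n_0$ for $y\le0$, with bounded derivatives of every order. We let it rise in small steps separated by long plateaus, so that
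\begin{itemize}
\item $\mathsf n'\le\delta_0(\mathsf n)$ and $d_1(\mathsf n(y))\le y_++d_1(n_0)+1$;
\item $|\mathsf n(y')-\mathsf n(y)|\le\delta_1(\mathsf n(y))$ whenever $|y'-y|\le d_1(\mathsf n(y))$.
\end{itemize}

\emph{Step 2. Leaving the vacuum.}
Let $\chi$ be smooth and non-decreasing, with $\chi=0$ exactly on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Consider the profile $\chi(\zeta)e^{2n_0\zeta}$, for which $\hat n\to n_0$ as $\xi\to\infty$. Let $0<\delta_2\le\min(\kappa^2/2,\delta_0(n_0))$, and choose $\xi_1$ so that $|\hat n-n_0|\le\delta_2$ for $\xi\ge\xi_1$. Take the solution with $\mu=0$ and $x=\xi+\nu_c$ for $\xi\le0$. If the constant $\nu_c$ is large, then $\mu$ and $r^{-2}A$ are at most $\kappa/100$ for $\xi\le\xi_1$.

For $\xi\ge\xi_1$ the rectangle $[0,3\kappa]\times(0,2\kappa]$ is forward invariant, because $q\le1-P/2$. In it $q\ge1-3\kappa$ and $r^{-2}A\le3\kappa$. While $P\le\kappa/10$, we have $\mu\le\kappa/5$ and $\hat nq-1\ge\kappa/2$. So $X$ reaches the compact segment $\{P=\kappa/10,\ 0\le\mu\le\kappa/5\}$.

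For $\hat n\equiv n_0$, every orbit in the rectangle converges to $X_{n_0}$ by the Poincar\'e-Bendixson theorem. Indeed, the vector field multiplied by $q/P$ has negative divergence, and the only other equilibrium is the origin, a saddle with stable manifold $\{P=0\}$. If $\delta_2$ is small, continuous dependence shows that our solution enters $\cO_{n_0}$, where it then stays. Denote it by $(\mu_c,x_c)(\xi)$, and fix $c_0\ge d_1(n_0)+2$ such that it lies in $\cO_{n_0}$ for $\xi\ge c_0$.

\emph{Step 3. Definition of the background.}
Let $Y$ be smooth, non-decreasing and unbounded, with $Y=0$ on $(-\infty,0]$, $Y'\le1$, and all derivatives bounded by universal constants. Let $\mathsf m(y_1,y_2)$ be a smoothed minimum. It is at most $\min(y_1,y_2)$, equals it when $|y_1-y_2|\ge1$, and has bounded derivatives, the two first ones being non-negative with sum $1$. Define
$$n(t,\zeta)=\mathsf n\big(\mathsf m(\zeta-\iota(t)-c_0,\,Y(\zeta_*-\zeta))\big),\qquad n_\infty(\zeta)=\mathsf n(Y(\zeta_*-\zeta)),$$
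$$\Gamma=\chi(\zeta-\iota)\exp\Big(2n_0\zeta-2\int_\zeta^\infty(n-n_0)\Big),\qquad\Gamma_\infty=\exp\Big(2n_0\zeta-2\int_\zeta^\infty(n_\infty-n_0)\Big).$$
For $\zeta\le\iota+c_0$, the profile is $k(t)\chi(\zeta-\iota)e^{2n_0(\zeta-\iota)}$ for some $k(t)>0$. For $\xi\le\iota+c_0$ we therefore take
\begin{equation}\label{core}
\mu=\mu_c(\xi-\iota),\qquad x=x_c(\xi-\iota)+\tfrac12\log k(t).
\end{equation}
For $\xi\ge\iota+c_0$, the choice of $\mathsf n$ gives \eqref{slow}. Hence the solution continues, with $X\in\cO_{n(t,\xi)}$.

Call a quantity \emph{local} at $\xi$ if it is bounded by a fixed function of $Y(|\xi|)$. Examples are $n$, $1/q$, $1/P_n$ and $\|H_n^{\pm1}\|$, and also $Y(|\xi|)$ itself. Only finitely many such functions occur below, the bounds for higher derivatives being polynomials in them. We choose $Y$ to grow so slowly that all of them are $\ls\Lambda(|\xi|)$.

Step 2 and \eqref{close} give (v), the second assertion in (vi), and the bounds on $\mu$, $\xi_x$ and $\Theta_0$ in (i). For $\xi\ge2\log\ep+c_0$ we have $B\approx e^{2n_0\xi}$ and $P\approx1$, so $x=n_0\xi+O(1)$. Everywhere $1\le dx/d\xi\ls\Lambda$, and $dx/d\xi\ge1+2\theta$ for $\xi\ge\iota+c_0$. This gives (ii) and the comparisons between $x$ and $\xi$ in (i).

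\emph{Step 4. The profile.}
For $\zeta\ge\iota$, the functions $n$ and $n_\infty$ differ on $[\zeta,\infty)$ only within distance $c_0+1+Y(|\zeta|)$ of $\zeta$. Hence $\Gamma/\Gamma_\infty$ and $|\rd_\zeta\Gamma|/\Gamma_\infty$ are local at $\zeta$. Time derivatives of $\Gamma$ vanish unless
$$\iota\le\zeta\le\iota_+:=\iota+c_0+1+Y(|\iota|),$$
and there $|\iota|\approx|\zeta|$. Thus $|\rd^\alpha\Gamma|\ls|\zeta|^{C_\alpha}\Gamma_\infty$ for $\zeta\le-1$. Since $n_\infty\to\infty$, this completes (vi).

For $\xi\ge\iota+c_0$, the ratio $\Gamma(t,\xi)/B$ is local, $\Gamma\ge\Gamma_\infty$, and $r^2=B/P$. So $\Gamma_\infty(\xi)\ls\Lambda r^2$. This extends to smaller $\xi$, since there $r$ decays like $e^\xi$ while $\Gamma_\infty$ decays at least like $e^{2\xi}$. Finally $\Gamma_\infty(\xi-d)\ls\Lambda e^{-2n_0d}\Gamma_\infty(\xi)$ for $d\ge-1$, and $\Lambda(|\xi|+d)\le\Lambda(|\xi|)(1+d)$ for $d\geq 0$. These bounds give (iii).

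\emph{Step 5. The linearization.}
By \eqref{lyap}, for $\iota+c_0\le\xi'\le\xi$ the fundamental matrix of the linearization of \eqref{planar} is
\begin{equation}\label{decay}
\ls\Lambda(|\xi'|)\exp\big(-c(\xi-\xi')/\Lambda(|\xi'|)\big).
\end{equation}
A variation $(\dot\mu,\dot\xi)$ at fixed $x$ corresponds to the variation $(\dot\mu-\mu_x\dot\xi/q,\ 2P\dot\xi/q)$ of $X$ at fixed $\xi$. This map and its inverse are local. On $[\iota,\iota+c_0]$ the linearized equation has bounded coefficients. For $\xi\le\iota$ it is $\dot\mu_x=-\dot\mu$, $\dot\xi_x=-\dot\mu/2$. The equation $\dot z_x=-\dot z$ decouples. This proves (iv).

\emph{Step 6. Derivatives.}
In the region \eqref{core}, all derivatives of $(\mu,x)$ in $(t,\xi)$ are bounded by powers of $|\iota|\ls|\xi|$. Let $\xi\ge\iota+c_0$. Pure $\xi$ derivatives of $\log B$ and $\hat n$, and hence of $X$, are bounded by powers of $\Lambda$. Derivatives of $\log B$ and $\hat n$ containing $\rd_t$ only involve the part $\zeta\le\iota_+$ of the integrals \eqref{M0}. They are therefore $\ls|\iota|^Ce^{-2\kappa(\xi-\iota_+)_+}$.

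Differentiate \eqref{planar} and use \eqref{decay} and $\iota_+-\iota\ls\Lambda(|\iota|)$. By induction, each derivative of $X$ containing $\rd_t$ is
$$\ls|\iota|^C\exp\big(-c(\xi-\iota)/\Lambda(|\iota|)\big).$$
This is $\ls|\xi|^C$ if $|\xi|\ge|\iota|/2$. Otherwise it is bounded, because $\Lambda(|\iota|)\le\log(e+|\iota|)$. So all derivatives of $\mu$ and of $x=\frac12\log(B/P)$ are bounded by powers of $|\xi|$. Since $dx/d\xi\ge1$, the same holds after passing to the variables $(t,x)$. This completes (i).
\end{proof}

\section{Estimates along the characteristics}\label{sec.char}

We call a smooth $U$, defined for $r\le R$ or for $r\le2R$, \emph{admissible} if
$$U-\bar U\in\cS^\theta,\qquad|\rd^\alpha(U-\bar U)|\le s^{\theta/2}\quad\mbox{for }|\alpha|\le1 .$$
Until Proposition \ref{prop.solution}, we replace $a$ by $a\chi_1(as^{-\theta})$ in $\Theta$ and in \eqref{char}-\eqref{moments}. Here $\chi_1$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The new $a$ belongs to $\cS^\theta$ and is at most $2s^\theta$. By Proposition \ref{prop.static}(i), for small $\ep$ every admissible $U$ satisfies
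\begin{equation}\label{Theta}
\mu<2/3,\qquad\Lambda^{-1}\ls\Theta_0,\Theta\ls1 .
\end{equation}

Given $(t,x,\eta,\ell)$, we follow \eqref{char} from $\eta$ to $0$. A prime denotes the value at the parameter $\eta'$ between $\eta$ and $0$, and a star denotes the value at $\eta'=0$. Put $d=\log(\cosh\eta/\cosh\eta')$. Since $d\ge\log\cosh(\eta-\eta')$, we have
\begin{equation}\label{integral}
\int e^{-yd}\,|d\eta'|\ls_y1\quad(y>0),\qquad\int e^{-yd}\,|d\eta'|\ls y^{-1/2}\quad(y\ge1),
\end{equation}
where the second constant is independent of $y$.

\begin{lemma}\label{lem.path}
Let $U$ be admissible. The characteristic exists up to $\eta'=0$, and uniformly over admissible $U$,
\begin{equation}\label{path}
x-x'\gtrsim d,\qquad s'\approx se^{-d},\qquad|t'-t|\ls s^{3/4},\qquad|\zeta'-\zeta|\ls s^{\theta/2}.
\end{equation}
Moreover $(t^*-t,\zeta^*-\zeta)\in\cS^\theta$. If $U+\tau W$ is admissible for $0\le\tau\le1$ and $W\in\cS^\gamma$ with $\gamma\ge\theta$, then $\rd_\tau(t^*-t,\zeta^*-\zeta)\in\cS^{\theta+\gamma}$.
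\end{lemma}

\begin{proof}
By \eqref{char} and \eqref{Theta}, $1\ls(dx/d\eta)/\tanh\eta\ls\Lambda$. This gives existence and the first bound. By \eqref{char} and \eqref{zeta}, $|dt/d\eta|\ls\Lambda s$ and $|d\zeta/d\eta|\ls s^{\theta/2}$. Since $s\approx e^\zeta\cosh\eta$, the other bounds in \eqref{path} follow from \eqref{integral} by a continuity argument.

At fixed $\eta$, use $Z=(t,\zeta)$ as coordinates in place of $(t,x)$. As $\rd_x\zeta=\Theta_0\gtrsim\Lambda^{-1}$ and the first derivatives of $\zeta$ lie in $\cS^0$, this does not change the classes $\cS^\gamma$. The equations become
$$dZ/d\eta=\mathcal V(\eta,Z,\ell),\qquad\mathcal V\in\cS^\theta,$$
because $e^\xi\in\cS^1$ and $\Theta-\Theta_0\in\cS^\theta$. By \eqref{path} and \eqref{integral}, each derivative of $\mathcal V$ has integral $\ls s^{\gamma'}$ along the characteristic, for every $0<\gamma'<\theta$. Gronwall's inequality for the successive variational equations gives the same bound for all derivatives of $Z'-Z$ in $(Z,\ell)$. Derivatives in the starting parameter follow from $\rd_\eta Z^*=-(\rd_ZZ^*)\mathcal V$.

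For the family $U+\tau W$, use at each $\tau$ its own coordinate $\zeta$. Every term produced by $\rd_\tau$ contains a factor $W$ or a derivative of $W$. Thus $\rd_\tau\zeta\in\cS^\gamma$ and $\rd_\tau\mathcal V\in\cS^{\theta+\gamma}$, and the same argument applies.
\end{proof}

We now prescribe the density at the pericenter. Set
\begin{equation}\label{Phi}
\Phi(t,x,\eta,\ell)=\Psi(t^*,\zeta^*,\ell),
\end{equation}
and let $\cM(U)$ be given by \eqref{moments}. The equation to be solved is
\begin{equation}\label{equation}
\cN(U):=U_x-\cG(U)=0,\qquad\cG(U):=G(U,\cM(U)).
\end{equation}

\begin{proposition}\label{prop.gain}
For admissible $U$, we have $\mathcal E(U):=\cG(U)-G_0(U)\in\cS^\theta$ and $N\in\cS^\theta$. If $U+W$ is also admissible and $W\in\cS^\gamma$ with $\gamma\ge\theta$, then $\mathcal E(U+W)-\mathcal E(U)\in\cS^{\theta+\gamma}$.
\end{proposition}

\begin{proof}
The integrand of \eqref{moments} is $r^{-2}\Phi\cosh^2\eta$ times a smooth function of $(\mu,a,\tanh\eta)$. On its support $|\ell-\zeta|\le2$. Replacing $a$ by $0$ and $(t^*,\zeta^*)$ by $(t,\zeta)$ turns the integral into $\cM_0$.

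By Lemma \ref{lem.path}, the difference of the two integrands is a sum of functions in $\cS^\theta$, each multiplied by $r^{-2}\cosh^2\eta$ and by a value of $\Psi$ or of one of its derivatives. These values are taken at points with second argument $\bar\xi-\log\cosh\eta+O(1)$, and at most $\bar\xi+1$. By Proposition \ref{prop.static}(iii), each derivative of the difference is $\ls s^{\gamma'}(\cosh\eta)^{-\kappa}$ for every $\gamma'<\theta$. Integrating gives $\cM(U)-\cM_0\in\cS^\theta$. For the last claim, differentiate along $U+\tau W$. This gains a factor in $\cS^\gamma$ in every term.
\end{proof}

\section{Approximate solutions}\label{sec.app}

\begin{proposition}\label{prop.app}
There is an admissible $U_0$ on $\{r\le2R\}$ with $\cN(U_0)\in\cS^\infty$ and $|\rd^\alpha(U_0-\bar U)|\le\frac12s^{\theta/2}$ for $|\alpha|\le1$.
\end{proposition}

\begin{proof}
Let $\mathcal L=\rd_x-\rd_UG_0(\bar U)$. Its coefficients lie in $\cS^0$ by Proposition \ref{prop.static}(iii). For $S\in\cS^\gamma$ with $\gamma>0$, solve $\mathcal LW=S$ by Duhamel's formula from $x=-\infty$. Proposition \ref{prop.static}(iv) and $dx\ls\Lambda\,d\bar\xi$ give $|W|\ls s^{\gamma'}$ for $\gamma'<\gamma$. Differentiating the equation and inducting gives $W\in\cS^\gamma$.

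Start from $U^0=\bar U$, for which $\cN(U^0)\in\cS^\theta$. Suppose that $U^j$ is admissible and $\cN(U^j)\in\cS^{(j+1)\theta}$. Define
$$W^j=-\chi_1(s/s_j)\,\mathcal L^{-1}\cN(U^j)\in\cS^{(j+1)\theta},\qquad U^{j+1}=U^j+W^j .$$
We take $s_j>0$, independent of the parameters, so small that
$$|\rd^\alpha W^j|\le2^{-j-2}s^{(j+1/2)\theta}\qquad\mbox{for }|\alpha|\le j+1 .$$
Then $U^{j+1}$ is admissible, and
\begin{multline*}
\cN(U^{j+1})=\big[\cN(U^j)+\mathcal LW^j\big]-\big[\mathcal E(U^{j+1})-\mathcal E(U^j)\big]\\
-\big[G_0(U^{j+1})-G_0(U^j)-\rd_UG_0(\bar U)W^j\big].
\end{multline*}
The first bracket is supported in $s\ge s_j$, so it lies in $\cS^\infty$. The second lies in $\cS^{(j+2)\theta}$ by Proposition \ref{prop.gain}. So does the third, by Taylor's formula and $U^j-\bar U\in\cS^\theta$.

Put $U_0=\bar U+\sum_jW^j$. Then $U_0-U^j\in\cS^{(j+1)\theta}$, and Proposition \ref{prop.gain} gives $\cN(U_0)\in\cS^{(j+1)\theta}$ for every $j$.
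\end{proof}

We can now choose the gauge. The constants in $|\rd^\alpha\cN(U_0)|\le C_{\alpha,j}s^j$ do not depend on it. Choose an increasing sequence $y_j\to\infty$ with $C_{\alpha,j+1}e^{-y_j}\le1$ for $|\alpha|\le j$. Let $\mathsf g=j$ on $[y_j,y_{j+1})$ for $j\geq1$, and $\mathsf g=1$ below $y_1$. Then, for every gauge,
$$|\rd^\alpha\cN(U_0)|\le C_\alpha s^{\mathsf g(|\bar\xi|)}.$$
\emph{We fix a gauge with $\Lambda\le1+\log\mathsf g$}, and from now on allow the constants to depend on it.

Since $|\bar\xi|\le|x|\le|\bar\xi|^2$, the numbers $\Lambda(|x|)$ and $\Lambda(|\bar\xi|)$ are comparable. In the next section $\Lambda$ means $\Lambda(|x|)$. For integers $k\ge1$ and $j\ge0$, define
$$w_k(x)=\exp\Big(-k\int_0^{|x|}\Lambda(y)^k\,dy\Big),\qquad\|V\|_{j,k}=\max_{i_1+i_2\le j}\ \sup_{t\in\R,\,r\le R}\frac{s^{i_1/2}|\rd_t^{i_1}\rd_x^{i_2}V|}{w_k}.$$
By Proposition \ref{prop.static}(i),
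$$-\log w_k\le C_k|\bar\xi|\big(1+\log\mathsf g(|\bar\xi|)\big)^{k+1}\le\tfrac12|\bar\xi|\,\mathsf g(|\bar\xi|)+C_k' .$$
Therefore
\begin{equation}\label{residual}
\|\cN(U_0)\|_{j,k}\le C_{j,k}\,\ep^{1/2}\qquad\mbox{for all }j,k .
\end{equation}

\section{Exact solutions near the center}\label{sec.exact}

Proposition \ref{prop.gain} gains decay but loses derivatives. The next estimate loses none.

\begin{proposition}\label{prop.volterra}
There are integers $k_0=k_1\le k_2\le\cdots$ and non-decreasing functions $H_{j,k}$ with the following property. Suppose that all the norms $\|V\|_{j,k}$ are finite and that $\|V\|_{1,k_1}\le1$. Let $W=\int_{-\infty}^xV\,dx'$. Then, for small $\ep$, $U=U_0+W$ is admissible, and for $k\ge k_j$,
\begin{equation}\label{volterra}
\|\cG(U)-\cG(U_0)\|_{j,k}\le\tfrac12\|V\|_{j,k}+H_{j,k}\big(\|V\|_{j-1,k+j}\big)\|V\|_{j-1,k+j}.
\end{equation}
The last term is absent for $j=0$.
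\end{proposition}

\begin{proof}
Since $w_k\le r^k\le s^k$, we have $W\in\cS^\infty$, and $U$ is admissible for small $\ep$. Write $\mathsf R$ for any quantity bounded by an expression like the last term of \eqref{volterra}, and set $\omega=(k\Lambda^k)^{-1/2}$. Explicit and implicit constants may depend on $j$ but not on $k$. We use two properties of the weights:
\begin{equation}\label{weights}
w_{k+1}\le s\,w_k,\qquad w_k(x')\le w_k(x)\,e^{-k\Lambda^k(x-x')}\quad(x'\le x).
\end{equation}
The first lets us absorb factors from $\cS^0$ in all lower order terms.

A derivative of $W$ containing $\rd_x$ is a lower order derivative of $V$. For pure time derivatives, \eqref{weights} and $\bar\xi_x\le1$ give
\begin{equation}\label{W}
s^{j/2}|\rd_t^jW|\le2\omega^2w_k\|V\|_{j,k}\qquad(k\ge j).
\end{equation}

\emph{Step 1. The equation for the difference of the characteristics.}
Fix a starting point $(t,x,\eta,\ell)$, and treat the value $s$ at that point as a constant. Let $\rd$ denote $s^{1/2}\rd_t$ or $\rd_x$, acting on the starting point. Let $\zeta_0$ be the function $\zeta$ computed from $U_0$. We write the characteristics of both $U$ and $U_0$ in the coordinates $(s^{-1/2}t,\zeta_0)$, and call them $Z$ and $Z_0$. They have the same starting value and satisfy
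$$\frac{dZ_0}{d\eta'}=\mathcal V(Z_0),\qquad\frac{dZ}{d\eta'}=\mathcal V(Z)+\mathcal W(Z).$$
As in Lemma \ref{lem.path}, every $Z$ derivative of $\mathcal V$ is $\ls(se^{-d})^{\theta/2}$. This holds also on the segment from $Z_0(\eta')$ to $Z(\eta')$.\footnote{By \eqref{path}, the segment has length $O(s^{3/4})$ in $t$ and $O(s^{\theta/2})$ in $\zeta_0$. It therefore stays in $\{r\le2R\}$, where $U_0$ is defined.}

Since \eqref{char} involves only $U$ and $U_x$, the term $\mathcal W$ is a smooth function of the values of $W$ and $V$, and vanishes when they do. Its coefficients lie in $\cS^0$, and its first derivatives in $(W,V)$ are $\ls(\Lambda')^C$ by \eqref{Theta}. The Jacobian of $(s'^{-1/2}t',x')$ with respect to $Z$, with $s'$ frozen, is $\ls\Lambda'e^{Cd}$. Separating the terms with $j$ derivatives on $(W,V)$, we obtain along the characteristic of $U$
\begin{equation}\label{calW}
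|\rd_Z^j\mathcal W|\le(\Lambda'e^d)^C\,w_k(x')\big(C\|V\|_{j,k}+\mathsf R\big).
\end{equation}
Now $\Lambda'\le\Lambda e^{x-x'}$ and $d\ls x-x'$. By \eqref{weights} and \eqref{integral}, for $k$ large depending on $j$,
\begin{equation}\label{kernel}
\int(\Lambda'e^d)^Cw_k(x')\,|d\eta'|\le C\Lambda^C\omega\,w_k(x).
\end{equation}
In particular, if $k_1$ is large, the hypothesis $\|V\|_{1,k_1}\le1$ gives $\int|\rd_Z(\mathcal V+\mathcal W)|\,|d\eta'|\ls1$. Hence $|\rd Z|+|\rd Z_0|\ls1$.

\emph{Step 2. Estimate of $\Delta=Z-Z_0$.}
We claim that for $k$ large depending on $j$,
\begin{equation}\label{Delta}
|\rd^j\Delta|\le\big(C\Lambda^C\omega\|V\|_{j,k}+\mathsf R\big)w_k(x).
\end{equation}
For $j=0$ this follows from \eqref{calW}, \eqref{kernel} and Gronwall's inequality. For $j\ge1$, the chain rule gives
$$\frac d{d\eta'}\rd^j\Delta=\rd_Z(\mathcal V+\mathcal W)(Z)\,\rd^j\Delta+\rd_Z^j\mathcal W(Z)\,(\rd Z)^j+\cdots,$$
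where for $j=1$ the second term has $\rd Z_0$ in place of $\rd Z$. Each omitted term contains a factor $\rd^i\Delta$ or $\rd_Z^i\mathcal W$ with $i<j$. Here the differences $\rd_Z^i\mathcal V(Z)-\rd_Z^i\mathcal V(Z_0)$ are estimated by the mean value theorem, so that no further derivative falls on $V$. The derivatives of $Z_0$ are in $\cS^0$ by Lemma \ref{lem.path}.

Apply the induction hypothesis and \eqref{calW} at order $i$, with $k+1$ in place of $k$. The omitted terms then have integral at most $\mathsf Rw_k(x)$. The second term is controlled by \eqref{calW} and \eqref{kernel}, and the first by Gronwall's inequality. This proves \eqref{Delta}.

\emph{Step 3. The moments.}
At $\eta'=0$ we have $\zeta^*=\zeta_0^*+W^\xi(Z^*)$, where $W^\xi$ is the $\xi$ component of $W$. By \eqref{weights}, \eqref{W} and \eqref{Delta}, $\rd^j[W^\xi(Z^*)]$ also obeys the bound \eqref{Delta}. So does, therefore, the difference of the arguments of $\Psi$ in \eqref{Phi} for $U$ and $U_0$.

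When $\rd^j$ falls on the difference of the two values of $\Phi$, the top order term carries a first derivative of $\Psi$. By Proposition \ref{prop.static}(iii),
$$r^{-2}\cosh^2\eta\,\big(|\Psi|+|\rd_\zeta\Psi|+s^{1/2}|\rd_t\Psi|\big)\ls\Lambda^C(\cosh\eta)^{-\kappa}$$
at the relevant points. The lower order terms lose only factors from $\cS^0$. The other factors in \eqref{moments}, and the function $G$, depend on $W$ pointwise and are handled by \eqref{W}. Integrating in $\eta$ and over $|\ell-\zeta|\ls1$, we obtain
$$|\rd^j(\cG(U)-\cG(U_0))|\le\big(C\Lambda^C\omega\|V\|_{j,k}+\mathsf R\big)w_k .$$
Finally $C\Lambda^C\omega=Ck^{-1/2}\Lambda^{C-k/2}\le\frac12$ for $k$ large.
\end{proof}

\begin{proposition}\label{prop.solution}
For small $\ep$, equation \eqref{equation} has an admissible solution $U$ on $\{r\le R\}$, with bounds for $U-\bar U\in\cS^\theta$ independent of $\ep$, $\zeta_*$ and $\iota$. Together with $f=\Phi/(16\pi^2L^4)$, it is a smooth solution of \eqref{vlasov}-\eqref{einstein}. Moreover:
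\begin{enumerate}
\item[(i)] $f=0$ and $U=\bar U$ where $\bar\xi\le\iota-C$, and $|p|\approx s/r$ on the support of $f$.
\item[(ii)] For fixed $\ep$ and $\zeta_*$, all derivatives of $f$ are bounded over compact subsets of $\{r>0\}$, uniformly in $\iota$.
\end{enumerate}
\end{proposition}

\begin{proof}
With $U=U_0+\int_{-\infty}^xV$, equation \eqref{equation} reads
$$V=\mathcal T(V):=\cG(U)-\cG(U_0)-\cN(U_0).$$
Using the constants of \eqref{residual}, define $b_{0,k}=2C_{0,k}\ep^{1/2}$ and
$$b_{j,k}=2C_{j,k}\ep^{1/2}+2H_{j,k}(b_{j-1,k+j})\,b_{j-1,k+j}.$$
Take $\ep$ so small that $b_{1,k_1}\le1$. By Proposition \ref{prop.volterra}, $\mathcal T$ preserves the set
$$\{V:\ \|V\|_{j,k}\le b_{j,k}\mbox{ for all }j\ge0,\ k\ge k_j\}.$$
This set is convex, and compact in $C^\infty_{\rm loc}$. The map $\mathcal T$ is continuous on it. Indeed, continuous dependence for \eqref{char} and dominated convergence give pointwise convergence of the images, and compactness upgrades this. The Schauder-Tychonoff theorem provides a fixed point.

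Suppose that $\Phi\ne0$ at some point. Then $\iota(t^*)<\zeta^*\le\bar\xi+1$. The function $e^{\iota/2}$ is uniformly Lipschitz, so \eqref{path} gives
$$e^{\iota(t)/2}\ls e^{\iota(t^*)/2}+s^{3/4}\ls s^{1/2}.$$
Thus $\bar\xi\ge\iota(t)-C$. Since $|\ell-\zeta|\le2$, Proposition \ref{prop.static}(ii) yields
$$|p|^{-1}=re^{-\xi}e^{\zeta-\ell}\approx r/s\ls s^{2\theta}.$$
So the cutoff of $a$ is inactive on the support of $\Phi$. Hence $f$ solves the true Vlasov equation, and $\cM(U)$ consists of its true moments. As $L\gtrsim\inf e^\iota>0$ on its support, $f$ is smooth.

Where $\bar\xi\le\iota-C$, equation \eqref{reduced} gives $z_x=-z$ and $\mu_x=z^2-\mu$. Since $U-\bar U\to0$ as $x\to-\infty$, we get $U=\bar U$ there. This proves (i). In particular the center is flat, and Proposition \ref{prop.bianchi} applies.

For (ii), note that $e^{\zeta^*}\approx L$ on the support. By Lemma \ref{lem.path} and Proposition \ref{prop.static}(vi), all derivatives of $\Phi$ in $(t,x,\eta,\ell)$ are $O(L^j)$ for every $j$, locally in $r>0$ and uniformly in $\iota$. There $|p|$ is bounded above and below. Derivatives of $\eta$ and $\ell$ in Cartesian position and momentum cost only finitely many powers of $L^{-1}$. This proves (ii).
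\end{proof}

\section{Proof of the main theorems (Theorems \ref{main.1} and \ref{main.2})}\label{sec.proof}

Fix $K$, and fix $\kappa$ with $25\kappa<\delta$. Below, $o(1)$ refers to $\ep\to0$.

\subsection{Closing the core}
Let $d_K(t)$ be a regularized distance to $\ep^2K$ \cite[Chapter VI]{Stein}. It is comparable to the distance, smooth off $\ep^2K$, and $|d_K^{(j)}|\ls d_K^{1-j}$ with universal constants. Put
$$\iota=2\log\ep-1/d_K,\qquad\zeta_*=\min(\iota(0),\iota(\ep^2)),$$
so that $\iota=-\infty$ exactly on $\ep^2K$. Let $\chi_2$ be smooth and non-decreasing, with $\chi_2(y)=y$ for $y\le1$ and $\chi_2$ constant for $y\ge2$. The functions
$$\iota_i=2\log\ep-i\,\chi_2\big(1/(i\,d_K)\big),\qquad i=1,2,\dots,$$
satisfy the conditions of Section \ref{sec.static} with a universal sequence $(c_j)$. Near any $t\notin\ep^2K$, they equal $\iota$ for large $i$.

Fix $\ep$ small, and let $(U_i,f_i)$ be the corresponding solutions from Proposition \ref{prop.solution}. Over compact subsets of $\{r>0\}$ they are bounded in $C^\infty$, with bounded momentum support. A subsequence converges to a smooth solution $(U,f)$. Near a point of the center with $t\notin\ep^2K$, all of them are, for large $i$, the same flat vacuum solution. So $(U,f)$ is smooth on
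$$(\R\times\{r\le R\})\setminus(\ep^2K\times\{0\}).$$

\begin{proposition}\label{prop.limit}
The limit has the following properties.
\begin{enumerate}
\item[(i)] $\mu<2/3$, $\ |\mu_t|+|\xi_t|\ls e^{-\xi/2}$, $\ |\xi|\gtrsim|x|^{1/2}$, and $0<1/\xi_x\ls1+(\zeta_*-\xi)_+$.
\item[(ii)] Where $\xi\ge\zeta_*+1$, and also for all $r$ at $t=0$ and $t=\ep^2$, we have $\mu\le4\kappa$, $\ D+z^2\le4\kappa$ and $\xi_x\ge1-4\kappa$. Everywhere $|z|+N=o(1)$.
\item[(iii)] $|\Ric|^2\gtrsim r^{-4}$ where $\xi\ge\iota+c_0+1$. For $t\in\ep^2K$, we have $\mu\to2/3$ as $r\to0$.
\item[(iv)] For $t\notin\ep^2K$, there are particles at $\xi=\iota(t)+1$ with $|p|\gtrsim e^{-2\theta\iota(t)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (i), (ii) and the limit of $\mu$ follow from Proposition \ref{prop.static}(i), (v), (vi), admissibility and Proposition \ref{prop.gain}. In the frame adapted to \eqref{metric}, the Einstein tensor has $00$ component $r^{-2}(\mu+\mu_x)$ and $01$ component $\pm r^{-2}e^\xi\mu_t/h$. Its square equals $|\Ric|^2$. Hence
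$$r^4|\Ric|^2\ge(\mu+\mu_x)^2-2e^{2\xi}\mu_t^2/h^2,$$
and (iii) follows from Proposition \ref{prop.static}(v). For (iv), evaluate \eqref{Phi} at $\eta=0$ and use $|p|\approx s/r\gtrsim s^{-2\theta}$.
\end{proof}

\subsection{Asymptotically flat data}
At $t=0$, multiply $f$ by a radial cutoff with values in $[0,1]$, equal to $1$ for $r\le4R/5$ and to $0$ for $r\ge R$. Solve the equations for $\mu$ and $z$ in \eqref{reduced} outwards, and define the second fundamental form by the momentum constraint. This changes nothing for $r\le4R/5$.

By Proposition \ref{prop.limit}(ii), as long as the new $\mu$ is at most $1/2$, the new $z$ is $o(1)$ and the new mass function is at most $m(0,R)+o(R)$. So the solution exists for all $r$ and is Reissner-Nordstr\"om for $r\ge R$. Its total mass satisfies $2M\le5\kappa R$. The data are smooth, $f_0$ has compact support, and \eqref{weak.data} holds.

We next locate the light rays of $(U,f)$, which solve $dt/dx=\pm e^\xi/h$. By Proposition \ref{prop.limit}(i), this expression and its $t$ derivative are bounded by an integrable function of $x$. So each point of the center, singular or not, emits exactly one outgoing ray. Along any ray, $d\xi/dx=(1+o(1))\xi_x$.

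Let $s_1=e^{\xi(0,\log(R/4))}\approx\ep$. Over times $O(\ep)$, the value of $\xi$ at $r\approx R$ changes by $o(1)$. By Proposition \ref{prop.limit}(i), (ii), an outgoing ray which leaves the center at a time $O(\ep)$ reaches $r=R/4$ after a time at most
$$\frac{(1+o(1))s_1}{(1-4\kappa)^{3/2}}+O(\ep^2)\le1.1\,s_1 .$$
Let $\underline C$ be the ingoing ray from $t=0$, $r=3R/4$. It reaches $r=R/4$ at a point $S$, at a time at least
$$(1-o(1))\,s_1\,\frac{3^{1-4\kappa}-1}{1-4\kappa}\ge1.9\,s_1 .$$
Thus the outgoing ray through $S$ leaves the center later than $0.8\,s_1\gg\ep^2$.

\subsection{The exterior region}
We use double null coordinates, $g=-\Omega^2du\,dv+r^2d\omega^2$. We need local existence and uniqueness for the Cauchy and characteristic problems, and the following extension principle. These are proved in \cite{DR} for $\e=0$ and in \cite{KU} for charged particles.

\begin{theorem}[Dafermos-Rendall \cite{DR}, Kehle-Unger \cite{KU}]\label{thm.ext}
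Consider a smooth spherically symmetric solution of \eqref{vlasov}-\eqref{einstein} on $([u_1,u_2]\times[v_1,v_2])\setminus\{(u_2,v_2)\}$, with $r>0$ and with compact momentum support over compact sets. If $\rd_ur<0\le\rd_vr$, then the solution extends smoothly to $(u_2,v_2)$, with compact momentum support.
\end{theorem}

Let $\mathcal D$ be the region $u\le u(S)$, $v\ge v(S)$ to the future of the initial slice. We solve in $\mathcal D$ with the truncated data on the initial slice and the data induced by $(U,f)$ on $\underline C$. By uniqueness, the result agrees with $(U,f)$ near $\underline C$.

Raychaudhuri's equation gives $\rd_ur<0$. As long as $\rd_vr>0$, we have $r\ge R/4$. Also $\rd_um\le0$ by the dominant energy condition, so $m\le M$. Hence
\begin{equation}\label{ext.mu}
1+4\Omega^{-2}\rd_ur\,\rd_vr=\frac{2m}r\le20\kappa,
\end{equation}and $\rd_vr$ cannot vanish. By Theorem \ref{thm.ext}, the solution exists in all of $\mathcal D$. We glue it to the part of $(U,f)$ with $t\ge0$, $u\le u(S)$ and $v\le v(S)$.

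The wave equation for $r$ and the energy condition give, in $\mathcal D$,
$$\rd_v\log(-\rd_ur)\le\frac{2m\,\rd_vr}{r^2(1-\mu)}\le\frac{4M\,\rd_vr}{r^2}.$$
So $-\rd_ur$ grows by at most a bounded factor along each outgoing ray. Let $u=u_0$ be the outgoing cone from $t=0$, $r=2R$, which lies in the Reissner-Nordstr\"om region. We conclude that
\begin{equation}\label{delta.r}
\sup_v\big(r(u_0,v)-r(u(S),v)\big)<\infty .
\end{equation}
In particular $r\to\infty$ along all outgoing cones in $\mathcal D$.

\subsection{Conclusion of the proof}
The slices $t=\mathrm{const}\in[0,\ep^2]$ are integral curves of $\nabla r$. We continue them as such into $\mathcal D$. They are spacelike, so $u$ decreases along them, and they cannot cross the initial slice. By \eqref{ext.mu} and \eqref{delta.r} they reach $r=\infty$. We obtain a solution of the form \eqref{metric} on
$$([0,\ep^2]\times\R^3)\setminus(\ep^2K\times\{0\}).$$
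The statements about $2m/r$ and $\Ric$ in Theorem \ref{main.2} follow from Proposition \ref{prop.limit} and \eqref{ext.mu}, after dividing $t$ by $\ep^2$. It remains to check that the data have the properties in Theorem \ref{main.1}.

Let $t_*=\ep^2\min K$, and let $O$ be the point $t=t_*$, $r=0$. Since the slices are Reissner-Nordstr\"om outside a fixed ball, $\nu(t,\infty)$ is finite and continuous on $[0,\ep^2]$. So $t_*$ corresponds to a finite Schwarzschild time $T$. As $t\uparrow t_*$ we have $\iota(t)\to-\infty$, and Proposition \ref{prop.limit}(iii), (iv) prove part (1).

Let $u=u_O$ be the outgoing cone from $O$. We showed that $u_O<u(S)$. Hence this cone reaches infinity, and the glued solution is smooth on both sides of it. The region $\{u<u_O\}$ is a globally hyperbolic development of the data, and in it $\rd_vr>0$. A larger development would contain an outgoing ray with $u=u_O$, and hence the center point $O$ from which it issues. This is impossible, because $|\Ric|^2$ is unbounded as $O$ is approached from $t<t_*$. So $\{u<u_O\}$ is the maximal future development, and part (3) follows.

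Finally, consider the ingoing radial null geodesics from the cone $u=u_0$. Give them affine parameters $\tau$ with $dr/d\tau=-1$ on that cone. Up to bounded factors, this is the normalization by parallel transport used in \cite{C99}. By Raychaudhuri's equation, $dr/d\tau\le-1$ afterwards. By \eqref{delta.r}, the geodesics reach $u=u_O$ after an affine length which is bounded uniformly in $v$. Thus future null infinity is incomplete. This proves part (2), and completes the proof of Theorems \ref{main.1} and \ref{main.2}. \qed

\end{document}
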